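\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{problem}{Problem}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}
\newtheorem{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diag}{diag}
\newcommand{\M}{\mathrm{M}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\KK}{\mathcal{K}}

\title[On the complexity of following the central path in SDO]
{On the complexity of following the central path in semi-definite optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
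After a reparametrization $\mu\mapsto\mu^{\rho}$, the central path of semi-definite optimization is analytic at its limit point, and higher-order interior point methods can use this to converge super-linearly. We determine how long it can take to reach that final regime. We construct problems with $n\times n$ matrices on which every path-following method needs $2^{\Omega(n^2)}$ steps, for any self-concordant barrier, any reparametrization, and predictors of any order $2^{o(n^2)}$. We also prove that the worst-case total curvature of the central path is $2^{\Theta(n^2)}$. The previous lower bounds, inherited from linear optimization, were $2^{\Omega(n)}$ and needed data of exponential bitsize. Ours persist, in the form $2^{n^{2-o(1)}}$, for integer data bounded by $n^4$. In particular, no path-following method has an iteration bound polynomial in the input size and the double logarithm of the accuracy. For data of polynomial bitsize, the worst-case number of steps needed to certify a negative optimal value is $2^{n^{2+o(1)}}$.
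\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

\subsection{Semi-definite optimization}
Let $\mathbb{S}^n$ be the space of real symmetric $n\times n$ matrices, with $\langle C,X\rangle=\Tr(CX)$. A \textit{semi-definite optimization} (SDO) problem of size $n$ and its dual are
\begin{align*}
&(\mathrm{P})\qquad \min\big\{\langle C,X\rangle \mid \langle A^i,X\rangle=b_i,\ i=1,\ldots,m,\ X\succeq 0\big\},\\
&(\mathrm{D})\qquad \max\Big\{b^Ty \mid \sum_{i=1}^m y_iA^i+S=C,\ S\succeq 0\Big\}.
\end{align*}
All problems in our theorems satisfy the following condition.

\begin{assumption}\label{slater}
The matrices $A^i$ are linearly independent, and both $(\mathrm P)$ and $(\mathrm D)$ are strictly feasible.
\end{assumption}

\noindent
The two problems then attain a common optimal value $v^*$, and $m\le n^2$. For a feasible $X$ we write $\gap(X):=\langle C,X\rangle-v^*$. When $(\mathrm P)$ is feasible, $(\mathrm D)$ is strictly feasible exactly when the sublevel sets of $(\mathrm P)$ are bounded. We will check the condition in this form.

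\subsection{Central path}
For each $\mu>0$ there is a unique feasible $(X(\mu),y(\mu),S(\mu))$ with $X(\mu)S(\mu)=\mu I$. These points form the \textit{central path}, an analytic semi-algebraic curve which tends to an optimal solution as $\mu\downarrow0$~\cite{Kl02}. By its \textit{total curvature} we mean that of the curve $X(\mu)$: the supremum, over all inscribed polygons, of the sum of the exterior angles~\cite{M50}.

Basu and Mohammad-Nezhad~\cite{BM23} proved that a substitution $\mu\mapsto\mu^\rho$ always makes the central path analytic at $\mu=0$, and suggested using it to design faster interior point methods (IPMs). Mohammad-Nezhad, Sampourmahani and Terlaky~\cite{MST26} have recently designed such a method. Under a regularity condition on the predictor, it reaches accuracy $\zeta$ in
\begin{equation}\label{two_phases}
N_0+O\big(\log\log(1/\zeta)\big)
\end{equation}
outer iterations. Here $N_0$ is the number of iterations spent before the local regime begins, and it depends on the problem.

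\subsection{Path-following methods}
A path-following method moves along simple arcs inside a neighborhood of the central path. To prove lower bounds we take generous versions of both notions.

\begin{definition}\label{def:central}
Let $R\ge1$. A feasible $X$ is \textit{$R$-central} if $Y_{ll}\le R X_{ll}$ for $l=1,\ldots,n$ and every feasible $Y$ with $\langle C,Y\rangle\le\langle C,X\rangle$.
\end{definition}

\noindent
The points of the usual narrow and wide neighborhoods are $O(n)$-central. The points near the central path of any $\vartheta$-self-concordant barrier are $O(\vartheta)$-central, see Lemma~\ref{neighborhoods}.

\begin{definition}\label{def:trajectory}
A continuous map from a compact interval to $\mathbb S^n$ is an \textit{arc of order $p$} if every linear form changes sign at most $p$ times along it. A \textit{trajectory of width $R$ and order $p$} is a continuous curve of $R$-central points which is a concatenation of finitely many arcs of order $p$. These arcs are its \textit{steps}.
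\end{definition}

\begin{example}
A line segment has order $1$. A Taylor polynomial of degree $p$ in $\mu^{1/\rho}$, or in any other parameter, has order $p$. So does a rational arc with a common denominator and numerators of degree $p$. By Descartes' rule of signs, so does any truncated Puiseux series with $p+1$ terms.
\end{example}

\section{Main results}\label{main}
A nonzero optimal value of a problem with integer data of bitsize $\tau$ is at least $2^{-\tau2^{O(n^2)}}$ in absolute value, see Section~\ref{sec:sign}. At this accuracy the term $\log\log(1/\zeta)$ in~\eqref{two_phases} is polynomial in the input size. Super-linear convergence therefore raises the hope of solving SDO exactly in polynomially many iterations, and everything depends on $N_0$.

\begin{problem}\label{main_problem}
How many steps can a path-following method be forced to take, if it may choose the barrier, the reparametrization and the order of its predictors? Is there a bound polynomial in $n$, $\tau$ and $\log\log(1/\zeta)$?
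\end{problem}

\subsection{Optimal bounds in the matrix size}

\begin{theorem}\label{thm:lower}
Let $n\ge216$, $R\ge1$, and $K:=\lfloor (n-16)/100\rfloor^2$. There exist an SDO problem of size $n$ with integer data and a number $\zeta>0$ such that:
\begin{enumerate}[\rm(a)]
\item every trajectory of width $R$ and order $p$ which reduces the gap from at least $1$ to at most $\zeta$ has at least $2^K/(p+1)$ steps;
\item the total curvature of the central path is at least $2^K-2$.
\end{enumerate}
\end{theorem}

\noindent
A standard argument shows that the exponent cannot be improved by more than a constant factor.

\begin{proposition}\label{prop:upper}
For every SDO problem of size $n$, every compact piece of the curve $X(\mu)$ is a single arc of order $2^{O(n^2)}$, and the total curvature of the central path is $2^{O(n^2)}$.
\end{proposition}

\noindent
Thus the worst-case total curvature is $2^{\Theta(n^2)}$, and so is the worst-case value of the least possible product of the number of steps and $p+1$.

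\subsection{Problems with small integer data}
The data in Theorem~\ref{thm:lower} have exponential bitsize. In linear optimization this is unavoidable, because IPMs solve linear problems in polynomial time. In SDO it can be avoided at almost no cost.

\begin{theorem}\label{thm:small}
For all large $n$ there exist an integer $K\ge n^2e^{-O(\sqrt{\log n})}$ and an SDO problem of size $n$, with integer data of absolute value at most $n^4$, such that:
\begin{enumerate}[\rm(a)]
\item every trajectory of width $2^{2^K}$ and order $p$ which reduces the gap from at least $1$ to at most $2^{-2^{9K}}$ has at least $2^K/(p+1)$ steps;
\item the total curvature of the central path is at least $2^K-2$.
\end{enumerate}
\end{theorem}

\noindent
In this theorem $K\le n^2$, so $\tau=O(\log n)$ and $\log\log(1/\zeta)=O(n^2)$. Hence the second question of Problem~\ref{main_problem} has a negative answer. The next result has no accuracy parameter at all.

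\begin{theorem}\label{thm:sign}
For all large $n$ there exist $K\ge n^2e^{-O(\sqrt{\log n})}$ and an SDO problem of size $n$, with rational data of bitsize $n^{O(1)}$ and $v^*<0$, such that every trajectory of width $2^{2^K}$ and order $p$ from a point of gap at least $1$ to a point with $\langle C,X\rangle\le0$ has at least $2^K/(p+1)$ steps.

Conversely, for every problem with integer data of bitsize $\tau$ and $v^*<0$, the short-step IPM started on the central path at $\mu=1$ reaches a negative objective value in $\tau2^{O(n^2)}$ steps.
\end{theorem}

\begin{remark}
In all three constructions $\gap(X(1))\ge1$, so the lower bounds apply to methods started on the central path at $\mu=1$. They hold whatever the exponent $\rho$. Raising the order $p$ saves steps only in proportion to the number of coefficients of each arc.
\end{remark}

\subsection{Outlines of the constructions and proofs}
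We make the central path run through the $2^K$ states of a binary counter with $K=k^2$ bits. Two diagonal entries $s_0,s_1$ of $X$ display the last bit, so that $s_0/s_1$ is alternately huge and tiny. Linear constructions of this kind spend a few inequalities on each bit. We have only $O(k)$ rows for $k^2$ bits.

To a state $\omega\in\{0,1\}^K$ we attach a number $u(\omega)$, and we relax the cone of measures on $\{0,1\}^K$ to a spectrahedral cone of moments. We must show that the relaxation still knows the following fact: a measure whose moments of $u^{6}$ and $u^{-6}$ are at most those of the state $\omega$ has almost no mass elsewhere. The proof has three ingredients.
\begin{itemize}
\item One spectral norm constraint bounds $k^2$ variables in absolute value. We use such two-sided bounds in place of sign constraints.
\item One Gram matrix performs $k^2$ approximate multiplications. Its cross terms are negligible because of the order in which the bits are laid out.
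\item The errors of all these multiplications are controlled by a single variance $\nu^2$. The multiplications in turn give $\nu^2\le(1+\nu)/2$, which closes the argument.
\end{itemize}
For Theorems~\ref{thm:small} and~\ref{thm:sign}, the large constants are generated inside the problem by repeated squaring. All squarings, and all multiplications by the resulting constants, are packed into one more Gram matrix.

Section~\ref{survey} discusses earlier work. Section~\ref{background} collects the tools we need and proves Proposition~\ref{prop:upper}. The cone is constructed in Section~\ref{sec:cone}. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:switching}, and Theorems~\ref{thm:small} and~\ref{thm:sign} in Section~\ref{sec:small}. Section~\ref{conclusion} lists open questions.

\section{Prior and related work}\label{survey}

\subsection{Complexity}
The short-step IPM reduces the gap by a factor $\zeta$ in $O(\sqrt n\log(1/\zeta))$ steps~\cite{Kl02,NN94}. The complexity of solving SDO exactly is open~\cite{R97}. The algorithm of Porkolab and Khachiyan~\cite{PK97} takes $n^{O(\min\{m,n^2\})}$ arithmetic operations, up to a polynomial factor. Khachiyan's example shows that small data can force doubly exponential numbers, see~\cite{PT24}, and Tarasov and Vyalyi~\cite{TV08} simulate arithmetic circuits by SDO with one small block per gate. Section~\ref{sec:small} uses the same idea with a denser packing.

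\subsection{Analyticity and convergence}
Under strict complementarity the central path is analytic at $\mu=0$~\cite{H02}, and super-linear convergence is classical~\cite{LSZ98}. The general case is studied in~\cite{BM22,BM23,MST26}. These results concern the last Puiseux branch of the central path, where the slow progress of straight steps can be cured by reparametrization. The obstruction we find lies before that branch.

\subsection{Curvature and lower bounds}
For linear problems with $n$ inequalities the total curvature is $2^{O(n)}$~\cite{DMS05,DSV12}, and there is an IPM which needs only $2^{O(n)}$ steps~\cite{ADLNV22}. The closest predecessors of this paper are the matching lower bounds. Allamigeon, Benchimol, Gaubert and Joswig~\cite{ABGJ18} constructed linear problems with total curvature $2^{\Omega(n)}$ on which log-barrier methods take $2^{\Omega(n)}$ steps. Allamigeon, Gaubert and Vandame~\cite{AGV22} extended the iteration bound to all self-concordant barriers. From these two papers we take the model of a method as a curve in a multiplicative neighborhood, and the principle that a central point is nearly the largest point of its sublevel set. To our knowledge, no stronger lower bounds for the curvature or for higher-order methods were known for SDO.

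The algebraic degrees of SDO and of its central curve are studied in~\cite{BM22,HST20,NRS10}, and the former can be $2^{\Omega(n^2)}$~\cite{FS18}. These degrees count complex points. They do not force the real central path to oscillate, and still less every curve near it.

\section{Background}\label{background}

\subsection{Neighborhoods of the central path}

\begin{lemma}\label{neighborhoods}
\begin{enumerate}[\rm(a)]
\item If $(X,y,S)$ is strictly feasible and $\lambda_{\min}(XS)\ge\gamma\langle X,S\rangle/n$ with $\gamma>0$, then $X$ is $(n/\gamma)$-central. In particular, $X(\mu)$ is $n$-central.
\item If $\Phi$ is a $\vartheta$-self-concordant barrier for the feasible set and $X$ minimizes $\langle C,\cdot\rangle+\mu\Phi$, then $X$ is $(4\vartheta+2)$-central.
\item Let $X$ be $R$-central and $\kappa\ge1$. If $X'$ is feasible, $X_{ll}\le\kappa X'_{ll}$ for all $l$, and $\gap(X')\le\kappa\gap(X)$, then $X'$ is $\kappa^2R$-central.
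\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b), let $Y$ be feasible with $\langle C,Y\rangle\le\langle C,X\rangle$.

(a) We have $\langle Y,S\rangle\le\langle X,S\rangle$ and $S\succeq(\gamma\langle X,S\rangle/n)X^{-1}$. Hence $\langle Y,X^{-1}\rangle\le n/\gamma$, and $Y\preceq(n/\gamma)X$.

(b) We have $\langle\nabla\Phi(X),Y-X\rangle\ge0$. By~\cite[Theorem~2.3.4]{Ren01}, this implies that $Y-X$ has length at most $4\vartheta+1$ in the Hessian norm at $X$. The unit ball of this norm around $X$ is feasible, so $X-(Y-X)/(4\vartheta+1)\succeq0$.

(c) Let $Y$ be feasible with $\gap(Y)\le\gap(X')$, and let $X^*$ be optimal. The point $\kappa^{-1}Y+(1-\kappa^{-1})X^*$ has gap at most $\gap(X)$. Thus $Y_{ll}\le\kappa RX_{ll}\le\kappa^2RX'_{ll}$.
\end{proof}

\subsection{Bounds from real algebraic geometry}

\begin{proposition}[\cite{M64} and Theorem~14.16 in~\cite{BPR06}]\label{rag}
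\begin{enumerate}[\rm(a)]
\item A subset of $\mathbb R^d$ defined by quadratic equations has at most $3^d$ connected components.
\item Let $f$ be a quartic polynomial in $d$ variables with integer coefficients of bitsize $\tau$. The projection of its real zero set to a coordinate axis is described by sign conditions on integer polynomials with coefficients of bitsize $\tau2^{O(d)}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
We follow the approach of~\cite{DMS05}. Let $\varphi$ be a linear form. The functions $\varphi(X(\mu))$ and $\varphi(X'(\mu))$ are analytic and semi-algebraic, so each vanishes identically or has finitely many zeros. Consider the linear equations of $(\mathrm P)$ and $(\mathrm D)$, the equation $XS=\mu I$, their derivatives with respect to $\mu$, and the equations $X=GG^T$, $\mu=t^2$, $t\bar t=1$. These are quadratic equations in $O(n^2)$ variables. They force $\mu>0$, $X=X(\mu)$ and $X'=X'(\mu)$, since the Jacobian of the central path equations is nonsingular~\cite[Theorem~3.3]{Kl02}. Adding $\varphi(X)=0$ or $\varphi(X')=0$ and using Proposition~\ref{rag}(a), we bound each finite number of zeros by $2^{O(n^2)}$. This proves the first claim.

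Now let $e_1,e_2,\ldots$ be the edge vectors of an inscribed polygon, and let $\varphi$ be a standard Gaussian linear form. The angle between $e_j$ and $e_{j+1}$ is $\pi$ times the probability that $\varphi(e_j)\varphi(e_{j+1})<0$. By the mean value theorem, the sequence $\varphi(e_j)$ has no more sign changes than $\varphi(X'(\mu))$. Hence the sum of the angles is $2^{O(n^2)}$.
\end{proof}

\subsection{Progression-free sets}
We use the construction of Ruzsa and Szemer\'edi~\cite{RS78} in the following form.

\begin{lemma}\label{behrend}
Let $\mathcal G$ be a set of cardinality $\Gamma\ge2$. There exist $\ell=\Gamma^{1/2}e^{O(\sqrt{\log\Gamma})}$, maps $\N_1,\N_2:\mathbb R^{\mathcal G}\to\mathbb R^{\ell\times3\ell}$ which write the coordinates of a vector in distinct positions of a zero matrix, and for each $g\in\mathcal G$ a map $\pi_g$ selecting one entry of a $3\ell\times3\ell$ matrix, such that
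\[
\pi_g\big(\N_1(v)^T\N_2(w)\big)=v_gw_g\qquad\text{for all }v,w\in\mathbb R^{\mathcal G}.
\]
\end{lemma}

\begin{proof}
By Behrend's theorem~\cite{B46}, the set $\{1,\ldots,\ell\}$ has a subset $\mathcal E$ with $\ell e^{-O(\sqrt{\log\ell})}$ elements and no three-term arithmetic progression. Choose $\ell$ with $\ell|\mathcal E|\ge\Gamma$, and label the elements $g$ by distinct pairs $(r,e)\in\{1,\ldots,\ell\}\times\mathcal E$. Put $v_g$ in position $(r,r+e)$ and $w_g$ in position $(r,r+2e)$, and let $\pi_g$ select the entry $(r+e,r+2e)$. A row $r'$ contributes to this entry only if $r'+e_1=r+e$ and $r'+2e_2=r+2e$ for some $e_1,e_2\in\mathcal E$. Then $e_1+e=2e_2$, so $e_1=e_2=e$ and $r'=r$.
\end{proof}

\section{A binary counter in a spectrahedral cone}\label{sec:cone}
In this section $k\ge2$ and $T\ge k$ are integers, $K:=k^2$, and
\[
T_i:=T^{64^i},\qquad i=0,\ldots,K.
\]
For a \textit{state} $\omega\in\{0,1\}^K$ we put
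\[
q_i(\omega):=\prod_{j>i}T_j^{\omega_j}\quad(0\le i\le K),\qquad u(\omega):=q_0(\omega).
\]
Since $\prod_{1\le j<i}T_j\le T_{i-1}^2<T_i$, the number $u$ increases strictly with $\sum_i\omega_i2^{i-1}$. Furthermore, $q_K=1$, $1\le q_i\le u\le T_K^2$, and
\begin{equation}\label{ratio}
(u/q_i)^a\le T_i^{a\omega_i}\,T_{i-1}^6\le T_i^4,\qquad 1\le i\le K,\quad|a|\le3.
\end{equation}

\subsection{Many products in one matrix product}

\begin{notation}
We identify $i\in\{1,\ldots,K\}$ with the pair $(r,c)\in\{1,\ldots,k\}^2$ for which $i=(r-1)k+c$. Given numbers $v_1,\ldots,v_K$, let $\M(v_i)$ be the $k\times k$ matrix with $v_i$ in position $(r,c)$. Let $\M'(v_i)$ be the $k\times(2k-1)$ matrix, with columns indexed by $1-k,\ldots,k-1$, which has $v_i$ in position $(r,c-r)$ and zeros elsewhere. For a $(2k-1)\times k$ matrix $P$ with rows indexed by $1-k,\ldots,k-1$, we put $P[i]:=P_{c-r,c}$.
\end{notation}

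\noindent
The next lemma is in the spirit of Strassen's degeneration of matrix multiplication to independent scalar products~\cite{S87}.

\begin{lemma}\label{cross_terms}
Suppose that $|v_i|\le T_i^{-1}$ and $|w_i|\le T_i^{15}$ for all $i$, and let $P:=\M'(v_i)^T\M(w_i)$. Then $|P[i]-v_iw_i|\le T_{i-1}^{16}$ for all $i$.
\end{lemma}

\begin{proof}
For $i=(r,c)$, the difference is a sum of fewer than $k$ terms $v_jw_l$, where $j=(r',c-r+r')$, $l=(r',c)$ and $r'\ne r$. If $r'<r$, then $l<i$ and $|v_jw_l|\le T_{i-1}^{15}$. If $r'>r$, then $l<j$ and $|v_jw_l|\le T_l^{15-64}\le1$. Finally, $k\le T_{i-1}$.
\end{proof}

\subsection{Definition of the cone}
Our cone is a sparse moment relaxation, compare~\cite{L01}. Below, $i$ ranges over $\{1,\ldots,K\}$, $\beta$ over $\{0,1\}$, and $a$ over integers. The variables are
\[
h_a\ \ (|a|\le6),\qquad z_{i,a,\beta}\ \ (|a|\le3),\qquad P_{a,\beta}\in\mathbb R^{(2k-1)\times k}\ \ (-3\le a\le2),\qquad G\in\mathbb S^k.
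\]
One may think of $h_a$ as the integral of $u^a$ for a measure on the states, and of $z_{i,a,\beta}$ as the integral of $q_i^a$ over the states with $\omega_i=\beta$. We use the linear expressions
\begin{gather*}
f_{i,a}:=z_{i+1,a,0}+T_{i+1}^az_{i+1,a,1}\quad(i<K),\qquad f_{K,a}:=h_0,\\
Q:=\M(T_i^{15}f_{i,1}),\qquad Z_{a,\beta}:=\M'(T_i^{-5}z_{i,a,\beta}).
\end{gather*}
Let $\|\cdot\|$ denote the spectral norm. The cone $\KK$ is defined by
\begin{align}
&f_{i,0}=h_0\ \text{ for all } i,\qquad \Tr G=\sum_iT_i^{30}f_{i,2},\label{C1}\\
&\begin{pmatrix}h_{a-1}&h_a\\h_a&h_{a+1}\end{pmatrix}\succeq0,&&|a|\le5,\label{C2}\\
&\big\|\M\big(T_i^{a\beta}\,T_{i-1}^{-8}\,z_{i,a,\beta}\big)\big\|\le h_a,&&|a|\le3,\label{C3}\\
&\big\|\M\big(T_i^{-1}(P_{a,\beta}[i]-T_i^{10}z_{i,a+1,\beta})\big)\big\|\le h_{a+1},&&-3\le a\le2,\label{C4}\\
&\begin{pmatrix}h_{2a}I&Z_{a,\beta}^T&P_{a,\beta}\\Z_{a,\beta}&h_0I&Q\\P_{a,\beta}^T&Q^T&G\end{pmatrix}\succeq0,&&-3\le a\le2.\label{C5}
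\end{align}
A constraint $\|A\|\le h$ stands for $\left(\begin{smallmatrix}hI&A\\A^T&hI\end{smallmatrix}\right)\succeq0$, and it bounds every entry of $A$ by $h$. Thus, if $x$ is the vector of all variables, then~\eqref{C2}--\eqref{C5} form one linear matrix inequality $B(x)\succeq0$. Its size is
\[
22+14\cdot2k+12\cdot2k+12(4k-1)=100k+10.
\]
We record that~\eqref{C3} implies
\begin{equation}\label{z_bound}
|z_{i,a,\beta}|\le T_i^{-a\beta}\,T_{i-1}^8h_a\le T_i^4h_a.
\end{equation}

For a state $\omega$ we define the point $x(\omega)$ by
\[
h_a=u^a,\qquad z_{i,a,\omega_i}=q_i^a,\qquad z_{i,a,1-\omega_i}=0,\qquad P_{a,\beta}=Z_{a,\beta}^TQ,\qquad G=Q^TQ.
\]

\begin{lemma}\label{states}
Every $x(\omega)$ belongs to $\KK$. If $x=\sum_\omega c_\omega x(\omega)$ with all $c_\omega>0$, then $B(x)\succ0$.
\end{lemma}

\begin{proof}
At $x(\omega)$ we have $f_{i,a}=q_i^a$, so~\eqref{C1} holds, and~\eqref{C2} is clear. By~\eqref{ratio}, the entries of the matrix in~\eqref{C3} are at most $T^{-2}u^a$. Hence~\eqref{C3} holds strictly, and~\eqref{z_bound} follows. We may therefore apply Lemma~\ref{cross_terms} to $u^{-a}Z_{a,\beta}$ and $u^{-1}Q$. It bounds the entries of the matrix in~\eqref{C4} by $T_i^{-1}T_{i-1}^{16}u^{a+1}\le T^{-2}u^{a+1}$, so~\eqref{C4} holds strictly too. With $Z=Z_{a,\beta}$, the matrix in~\eqref{C5} is
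\[
(Z,I,Q)^T(Z,I,Q)+\diag(u^{2a}I-Z^TZ,0,0).
\]
Here $u^{2a}I-Z^TZ\succ0$, because~\eqref{z_bound} gives $\|Z\|^2\le u^{2a}\sum_iT_i^{-2}<u^{2a}$. Thus $x(\omega)\in\KK$.

Now consider a positive combination. The blocks~\eqref{C2} are positive definite because $u$ is not constant, and we have seen that~\eqref{C3} and~\eqref{C4} are strict. A vector $(\xi_1,\xi_2,\xi_3)$ in the kernel of~\eqref{C5} satisfies $\xi_1=0$ and $\xi_2+Q(\omega)\xi_3=0$ for all $\omega$. The first row of this equation is a linear relation among the functions $q_1,\ldots,q_k,1$. They are linearly independent, since $q_c$ depends on $\omega_{c+1}$ and the later ones do not. Hence $\xi_3=0$ and $\xi_2=0$.
\end{proof}

\subsection{The main estimate}
The variables $z_{i,a,\beta}$ are not constrained to be nonnegative, and the multiplications in~\eqref{C5} are only approximate. Nevertheless, the two extreme moments determine the last bit.

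\begin{proposition}\label{key}
Let $\omega$ be a state and $u=u(\omega)$. If $x\in\KK$ satisfies $h_{-6}\le u^{-6}$ and $h_6\le u^6$, then
\[
|z_{1,0,1-\omega_1}|\le T_1^{-2}.
\]
\end{proposition}

\begin{proof}
By~\eqref{C2}, the sequence $h_a/u^a$ is nonnegative and convex in $a$. Hence $0\le h_a\le u^a$ for all $|a|\le6$. Write $q_i=q_i(\omega)$, and put
\[
w_{i,a,\beta}:=z_{i,a,\beta}/q_i^a,\qquad Q_*:=\M(T_i^{15}q_i),\qquad D:=G-Q_*^TQ-Q^TQ_*+h_0Q_*^TQ_*.
\]
Multiplying~\eqref{C5} on the left by $\left(\begin{smallmatrix}I&0&0\\0&-Q_*^T&I\end{smallmatrix}\right)$ and on the right by its transpose, we get
\[
\begin{pmatrix}h_{2a}I&P_{a,\beta}-Z_{a,\beta}^TQ_*\\(P_{a,\beta}-Z_{a,\beta}^TQ_*)^T&D\end{pmatrix}\succeq0.
\]
Thus $\nu:=\sqrt{\Tr D}/u$ is well defined, and every entry of $P_{a,\beta}-Z_{a,\beta}^TQ_*$ is at most $u^{a+1}\nu$ in absolute value.

\medskip\noindent
\textit{Step 1: $w_{i,a,\beta}$ hardly depends on $a$.} Let $-3\le a\le2$. By~\eqref{C4},
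\[
\big|P_{a,\beta}[i]-T_i^{10}z_{i,a+1,\beta}\big|\le T_iu^{a+1}.
\]
By~\eqref{z_bound}, Lemma~\ref{cross_terms} applies to $u^{-a}Z_{a,\beta}$ and $u^{-1}Q_*$, and it gives
\[
\big|(Z_{a,\beta}^TQ_*)[i]-T_i^{10}q_iz_{i,a,\beta}\big|\le T_iu^{a+1}.
\]
Hence $T_i^{10}q_i^{a+1}|w_{i,a+1,\beta}-w_{i,a,\beta}|\le u^{a+1}(2T_i+\nu)$. Using~\eqref{ratio}, we obtain
\begin{equation}\label{step1}
|w_{i,a+1,\beta}-w_{i,a,\beta}|\le T_i^{-6}(2T_i+\nu)\le T_i^{-4}(1+\nu).
\end{equation}

\medskip\noindent
\textit{Step 2: the wrong value of a bit has small moments.} Let $\beta=1-\omega_i$, and first take $a=3(\beta-\omega_i)=\pm3$. By~\eqref{z_bound} and~\eqref{ratio},
\[
|w_{i,a,\beta}|\le T_i^{-a\beta}\,T_{i-1}^8(u/q_i)^a\le T_i^{a(\omega_i-\beta)}\,T_{i-1}^{14}=T_i^{-3}T_{i-1}^{14}.
\]
At most six applications of~\eqref{step1} now give
\begin{equation}\label{step2}
|w_{i,a,1-\omega_i}|\le2T_i^{-3}T_{i-1}^{14}(1+\nu)\qquad\text{for all }|a|\le3.
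\end{equation}

\medskip\noindent
\textit{Step 3: $\nu\le1$.} By~\eqref{C1},
\[
\Tr D=\sum_{i=1}^KT_i^{30}q_i^2\,V_i,\qquad V_i:=\frac{f_{i,2}}{q_i^2}-2\frac{f_{i,1}}{q_i}+f_{i,0}.
\]
We have $V_K=0$. For $i<K$ put $j=i+1$. Since $q_i=T_j^{\omega_j}q_j$,
\[
V_i=\sum_{\beta=0}^1\Big(T_j^{2(\beta-\omega_j)}w_{j,2,\beta}-2T_j^{\beta-\omega_j}w_{j,1,\beta}+w_{j,0,\beta}\Big).
\]
The term with $\beta=\omega_j$ is at most $2T_j^{-4}(1+\nu)$ by~\eqref{step1}. The other term is at most $8T_j^{-1}T_i^{14}(1+\nu)$ by~\eqref{step2}. As $T_j=T_i^{64}$, we get $V_i\le10T_i^{-50}(1+\nu)$. Since $q_i\le u$, it follows that
\[
\nu^2\le10(1+\nu)\sum_{i=1}^{K-1}T_i^{-20}\le\tfrac12(1+\nu),
\]
and so $\nu\le1$.

\medskip
Finally,~\eqref{step2} with $i=1$ and $a=0$ gives $|z_{1,0,1-\omega_1}|\le4T_1^{-3}T^{14}\le T_1^{-2}$.
\end{proof}

\subsection{A normal form}\label{sec:normal}
The constraints~\eqref{C1}--\eqref{C5} contain $O(K)$ coefficients other than $0$ and $\pm1$. Up to sign, each is a product of a bounded number of factors $T_i^{\pm1}$. We enlarge $x$ by the entries of $B(x)$, and by auxiliary variables which apply these factors one at a time. Keeping the same names, we then have
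\[
\KK=\{x\in\mathbb R^d\mid Lx=0,\ B(x)\succeq0\},\qquad d=O(K),
\]
where the entries of $B(x)$ are coordinates of $x$. Each of the $O(K)$ equations in $Lx=0$ is either \textit{plain}, with coefficients in $\{0,\pm1\}$, or a \textit{scaling} $x_\alpha-T_i^{-1}x_{\alpha'}=0$ with $0\le i\le K$.

\begin{lemma}\label{error_bound}
There is an absolute integer constant $c_0$ such that $H:=T_K^{K^{c_0}}$ satisfies $H\ge T_K^{50}$ and:
\begin{enumerate}[\rm(a)]
\item $\|x\|_\infty\le H\max\{h_{-6},h_6\}$ for every $x\in\KK$;
\item if $B(x)\succeq0$, then there is $\hat x\in\KK$ with $\|x-\hat x\|_\infty\le H\|Lx\|_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $h:=\max\{h_{-6},h_6\}$. By~\eqref{C2}, $0\le h_a\le h$ for all $a$. By~\eqref{z_bound} and~\eqref{C1}, the numbers $|z_{i,a,\beta}|$ and $\Tr G$ are at most $T_K^{O(1)}h$. This bounds the diagonal of $B(x)$, hence all its entries, and also the auxiliary variables.

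(b) The matrix $T_KL$ has integer entries bounded by $T_K$. By Cramer's rule there is $x'$ with $Lx'=0$ and $\|x-x'\|_\infty\le T_K^{O(K)}\|Lx\|_\infty$. Let $x^\circ:=\sum_\omega x(\omega)$. A bounded power of $T_K$ times $B(x^\circ)$ is a positive definite integer matrix with entries at most $T_K^{O(1)}$. Its determinant is at least $1$, so $\lambda_{\min}(B(x^\circ))\ge T_K^{-O(k)}$. Hence $\hat x:=x'+\eta x^\circ$ lies in $\KK$ for some $0\le\eta\le T_K^{O(K)}\|Lx\|_\infty$.
\end{proof}

\noindent
We will use Proposition~\ref{key} in the following form.

\begin{lemma}\label{robust}
Let $0<\varepsilon\le H^{-8}$, let $\omega$ be a state, and put $u=u(\omega)$ and $\sigma:=\varepsilon^{1/2}u^3$. Suppose that $\|x-\hat x\|_\infty\le\varepsilon T_1^{-2}$, where $\hat x\in\KK$ has $\hat h_{-6}\le3\varepsilon$ and $\hat h_6\le3\varepsilon u^{12}$. Then
\[
|z_{1,0,1-\omega_1}|<(\sigma/T)^2\qquad\text{and}\qquad\|x\|_\infty\le\varepsilon^{3/4}<\sigma/(2T).
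\]
\end{lemma}

\begin{proof}
Proposition~\ref{key}, applied to $\hat x/(3\sigma^2)$, gives $|z_{1,0,1-\omega_1}|\le4\sigma^2T_1^{-2}$. Lemma~\ref{error_bound}(a) gives $\|x\|_\infty\le4u^{12}H\varepsilon\le H^2\varepsilon\le\varepsilon^{3/4}$. The last inequality of the lemma follows from $\varepsilon^{1/4}\le H^{-2}$.
\end{proof}

\section{Long and winding central paths}\label{sec:switching}

\subsection{Switching problems}

\begin{definition}\label{def:switching}
An SDO problem is \textit{$(N,R)$-switching} if there are levels $v^*+1\ge\lambda_1>\cdots>\lambda_N>v^*$, a matrix $X^0$, and disjoint sets $I_0,I_1$ of matrix positions, each meeting the diagonal, with the following properties.
\begin{enumerate}[\rm(S1)]
\item On $I_\beta$ the matrix $X^0$ vanishes, and every feasible $X$ takes a single value $s_\beta(X)$.
\item Let $1\le j\le N$ and $\beta=j\bmod2$. There is a feasible $Y_j$ with $\langle C,Y_j\rangle\le\lambda_j$ such that, for every feasible $X$ with $\langle C,X\rangle\le\lambda_j$, all entries of $X-X^0$ outside $I_\beta$ are less than $s_\beta(Y_j)/R$ in absolute value.
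\item There is an index $l$ with $C_{ll}=1$ and $A^i_{ll}=0$ for all $i$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{consequences}
For an $(N,R)$-switching problem of size $n$ the following hold.
\begin{enumerate}[\rm(a)]
\item Every trajectory of width $R$ and order $p$ along which the objective value falls from at least $\lambda_1$ to at most $\lambda_N$ has at least $N/(p+1)$ steps.
\item $\gap(X(1))\ge1$.
\item If $R\ge32n^2$, then the total curvature of the central path is at least $N-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Throughout, $\beta=j\bmod2$ and $\sigma_j:=s_\beta(Y_j)$.

(a) Let $X_j$ be the first point of the trajectory with objective value $\lambda_j$. These points occur in the order of their indices. Since $X_j$ is $R$-central, (S2) gives
\[
s_\beta(X_j)\ge\sigma_j/R>s_{1-\beta}(X_j).
\]
Thus the linear form $s_0-s_1$ alternates in sign on $X_1,\ldots,X_N$. One step contains at most $p+1$ of these points.

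(b) By (S3), the $(l,l)$ entry of $S(1)=X(1)^{-1}$ is $1$. Subtracting $1$ from the $(l,l)$ entry of $X(1)$ therefore leaves a positive semi-definite matrix. This matrix is feasible, and its objective value is smaller by $1$.

(c) By (b), the central path passes in order through points $X_j$ of objective value $\lambda_j$. By Lemma~\ref{neighborhoods}(a), $s_\beta(X_j)\ge\sigma_j/n$. Applying (S2) to $Y_{j+1}$ at level $j$, and to $X_{j+1}$ at level $j+1$, we get $\sigma_{j+1}<\sigma_j/R$ and $s_\beta(X_{j+1})<\sigma_{j+1}/R$. Hence the chord $X_j-X_{j+1}$ takes on $I_\beta$ a single value, which is at least $\sigma_j/(2n)$. Its other entries have Frobenius norm at most $2n\sigma_j/R$. So the angle between this chord and the indicator matrix of $I_\beta$ is at most $4n^2/R\le1/8$. The two indicator matrices are orthogonal. Therefore each of the $N-2$ exterior angles of the polygon $X_1\cdots X_N$ is at least $\pi/2-1/4>1$.
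\end{proof}

\subsection{Proof of the lower bound}
We display the last bit by two new variables $s_0,s_1$ subject to
\begin{equation}\label{display}
s_\beta\ge0,\qquad\begin{pmatrix}1&s_\beta\\s_\beta&z_{1,0,\beta}\end{pmatrix}\succeq0,\qquad\beta=0,1.
\end{equation}
We put the problems below in the form $(\mathrm P)$ by letting $X$ be the block diagonal matrix of all their constraints, and by discarding dependent equations. An identity block can be appended to reach any larger size. The set $I_\beta$ consists of the three positions of $s_\beta$. We number the states $j=1,\ldots,2^K$ in decreasing order of $u$, so that the $j^{\mathrm{th}}$ state has $\omega_1=j\bmod2$ and the last one has $u=1$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $k=\lfloor(n-16)/100\rfloor$, choose an integer $T\ge\max\{R,32n^2\}$, and put $\varepsilon:=H^{-8}$. Consider the problem
\[
\min\big\{h_6\mid x\in\KK,\ h_{-6}=\varepsilon,\ \eqref{display}\big\}.
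\]
It has size $100k+16$, and its equations have integer coefficients after clearing denominators. It is strictly feasible by Lemma~\ref{states}, and its sublevel sets are bounded by Lemma~\ref{error_bound}(a). The variable $h_6$ occurs in a single diagonal position and in no other constraint, so (S3) holds. Let $X^0$ be the matrix obtained by setting all variables to zero. Then (S1) holds.

For the $j^{\mathrm{th}}$ state $\omega$, put $\lambda_j:=2\varepsilon u^{12}$, and define $Y_j$ by
\begin{equation}\label{witness}
x=\varepsilon u^6x(\omega),\qquad s_{\omega_1}=\sigma=\varepsilon^{1/2}u^3,\qquad s_{1-\omega_1}=0.
\end{equation}
This point is feasible, with objective value $\varepsilon u^{12}$. In particular $0\le v^*\le\varepsilon$, so all levels lie in $(v^*,v^*+1]$. A feasible point of objective value at most $\lambda_j$ satisfies the hypothesis of Lemma~\ref{robust} with $\hat x=x$. Together with $s_{1-\omega_1}^2\le z_{1,0,1-\omega_1}$, that lemma gives (S2) with $T$ in place of $R$. So the problem is $(2^K,T)$-switching, and Lemma~\ref{consequences} proves the theorem with $\zeta=\varepsilon$.
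\end{proof}

\section{Reduction to small integer data}\label{sec:small}
In this section $k$ is sufficiently large. We put
\[
\theta_0:=K^{-2},\qquad\theta_{j+1}:=\theta_j^2,\qquad T:=1/\theta_K,\qquad\varepsilon:=\theta_{8K}.
\]
Then $T\ge2^{2^K}$ and $T_i^{-1}=\theta_{K+6i}$. Furthermore, $\varepsilon=T_K^{-2^K}\le H^{-8}$ and $\varepsilon^4\ge2^{-2^{9K}}$. Every scaling of Section~\ref{sec:normal} now has the form $x_\alpha=\theta_jx_{\alpha'}$ with $j\le7K$.

\subsection{Generating the constants}
We introduce variables $t_0,\ldots,t_{8K}$. Let $\mathcal G$ consist of elements $g_0,\ldots,g_{8K}$ and one element for each scaling, so that $\Gamma=|\mathcal G|=O(K)$. Define
\[
(v_g,w_g,v'_g):=\begin{cases}(t_j,\,t_j,\,0)&\text{if }g=g_j,\\(0,\,t_j,\,x_{\alpha'})&\text{if $g$ is the scaling }x_\alpha=\theta_jx_{\alpha'}.\end{cases}
\]
With the maps of Lemma~\ref{behrend}, put $\Theta:=(\N_1(v),\N_2(w))$ and $W:=\N_1(v')$. We introduce matrix variables $E\in\mathbb S^{6\ell}$ and $F\in\mathbb R^{3\ell\times6\ell}$, which stand for $\Theta^T\Theta$ and $W^T\Theta$. Let $E_{12}$ be the upper right $3\ell\times3\ell$ block of $E$, and let $F_2$ be the right half of $F$. We impose
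\begin{gather}
\begin{pmatrix}I&\Theta&W\\\Theta^T&E&F^T\\W^T&F&I\end{pmatrix}\succeq0,\qquad K^2t_0=1,\qquad t_{j+1}=\pi_{g_j}(E_{12})\quad(0\le j<8K),\label{gram}\\
x_\alpha=\pi_g(F_2)\qquad\text{for each scaling }g:\ x_\alpha=\theta_jx_{\alpha'}.\label{products}
\end{gather}
Let $\Theta_*$ be the value of $\Theta$ when $t_j=\theta_j$ for all $j$, and put $v_0:=\|\Theta_*\|_F^2\le2\Gamma K^{-4}$.

\begin{lemma}\label{lock}
If~\eqref{gram} holds, then $\Tr E\ge v_0$. Put $\delta:=\sqrt{2(\Tr E-v_0)}$. The entries of $\Theta-\Theta_*$ and of $F-W^T\Theta_*$ are at most $\delta$ in absolute value, and those of $E-\Theta_*^T\Theta_*$ are at most $\delta^2+2\delta$.
\end{lemma}

\begin{proof}
The Schur complement $\Sigma:=E-\Theta^T\Theta$ is positive semi-definite, so its entries are bounded by $\Tr\Sigma$. By Lemma~\ref{behrend}, $t_{j+1}\ge t_j^2-\Tr\Sigma$. Hence
\[
t_{j+1}-\theta_{j+1}\ge2\theta_j(t_j-\theta_j)-\Tr\Sigma.
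\]
Since $t_0=\theta_0$ and $2\theta_j\le1/2$, induction gives $t_j-\theta_j\ge-2\Tr\Sigma$ for all $j$. The variables $t_j$ fill at most $2\Gamma$ positions of $\Theta$, and so
\[
\Tr\big(\Theta_*^T(\Theta-\Theta_*)\big)\ge-4\Gamma K^{-2}\Tr\Sigma\ge-\tfrac14\Tr\Sigma.
\]
Put $\Delta:=\Theta-\Theta_*$ and $D:=\Sigma+\Delta^T\Delta\succeq0$. Then
\begin{equation}\label{E_identity}
E-\Theta_*^T\Theta_*=D+\Theta_*^T\Delta+\Delta^T\Theta_*.
\end{equation}
Taking traces, we get $\Tr E-v_0\ge\Tr D-\frac12\Tr\Sigma\ge\frac12\Tr D\ge0$. Thus $\|\Delta\|_F^2\le\Tr D\le\delta^2$. The bound for $E$ follows from~\eqref{E_identity} and $\|\Theta_*\|_F\le1$. Finally, multiplying the matrix in~\eqref{gram} on the left by $\left(\begin{smallmatrix}-\Theta_*^T&I&0\\0&0&I\end{smallmatrix}\right)$ and on the right by its transpose gives
\[
\begin{pmatrix}D&(F-W^T\Theta_*)^T\\F-W^T\Theta_*&I\end{pmatrix}\succeq0,
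\]
which proves the bound for $F$.
\end{proof}

\subsection{The problem with small data}
Let $J(x)$ be a square matrix of size $O(k)$ which lists the coordinates of $x$, padded with zeros. Using two more variables $\eta_1,\eta_2$, we define
\begin{equation}\label{small_problem}
\begin{aligned}
\min\quad&\Tr E+\eta_2\\
\text{s.t.}\quad&B(x)\succeq0,\quad\|J(x)\|\le1,\quad\text{the plain equations of }Lx=0,\\
&\eqref{display},\quad\eqref{gram},\quad\eqref{products},\quad h_{-6}=t_{8K},\\
&\begin{pmatrix}1&h_6\\h_6&\eta_1\end{pmatrix}\succeq0,\qquad\begin{pmatrix}1&\eta_1\\\eta_1&\eta_2\end{pmatrix}\succeq0.
\end{aligned}
\end{equation}
The last two blocks give $\eta_2\ge h_6^4$. This fourth power makes the error $\delta$ of Lemma~\ref{lock} negligible compared with $h_6$.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Problem~\eqref{small_problem} has size $10\ell+O(k)=ke^{O(\sqrt{\log k})}$. Given $n$, we take the largest $k$ for which this size is at most $n$. Then $K\ge n^2e^{-O(\sqrt{\log n})}$ and $T\ge32n^2$. Every variable is an entry of $X$, and every equation other than $K^2t_0=1$ has coefficients in $\{0,\pm1\}$. After doubling the equations, the data are therefore integers bounded by $2K^2\le n^4$.

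Let $x\in\KK$ satisfy $h_{-6}=\varepsilon$ and $\|x\|_\infty\le\varepsilon^{3/4}$, and let $s_0,s_1$ satisfy~\eqref{display}. Then $\|W\|<1$ and $\|J(x)\|<1$. By Lemma~\ref{behrend}, the choice
\begin{equation}\label{extension}
t_j=\theta_j,\qquad E=\Theta_*^T\Theta_*,\qquad F=W^T\Theta_*,\qquad\eta_1=h_6^2,\qquad\eta_2=h_6^4
\end{equation}
extends this point to a feasible point of objective value $v_0+h_6^4$. By Lemma~\ref{robust}, this applies to the points~\eqref{witness} and to their convex combinations. Take a convex combination with all weights positive, take $s_0,s_1$ small and positive, and replace $E,\eta_1,\eta_2$ by $\Theta_*^T\Theta_*+I,1,2$. By Lemma~\ref{states}, the resulting point is strictly feasible. The diagonal of $X$ is bounded on every sublevel set. Thus Assumption~\ref{slater} holds.

Let $X^0$ be given by $\Theta=\Theta_*$ and $E=\Theta_*^T\Theta_*$, with all other variables zero. Then (S1) holds, and so does (S3), at the position of $\eta_2$. For the $j^{\mathrm{th}}$ state $\omega$, let $Y_j$ be given by~\eqref{witness} and~\eqref{extension}, and put
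\[
\lambda_j:=v_0+(2\varepsilon u^{12})^4.
\]
The objective value of $Y_j$ is $v_0+(\varepsilon u^{12})^4$. Together with Lemma~\ref{lock}, this gives
\begin{equation}\label{optimal_value}
v_0\le v^*\le v_0+\varepsilon^4.
\end{equation}
Hence all levels lie in $[v^*+\varepsilon^4,v^*+1]$.

To check (S2), take a feasible point of objective value at most $\lambda_j$. Both $\Tr E-v_0$ and $\eta_2$ are nonnegative, so both are at most $(2\varepsilon u^{12})^4$. Therefore
\begin{equation}\label{level_bounds}
h_6\le2\varepsilon u^{12},\qquad\delta\le6\varepsilon^2u^{24}\le H\varepsilon^2,\qquad|h_{-6}-\varepsilon|\le\delta.
\end{equation}
By~\eqref{products} and Lemmas~\ref{behrend} and~\ref{lock}, every scaling holds up to an error $\delta$, that is, $\|Lx\|_\infty\le\delta$. Lemma~\ref{error_bound}(b) gives $\hat x\in\KK$ with $\|x-\hat x\|_\infty\le H^2\varepsilon^2\le\varepsilon T_1^{-2}$. By~\eqref{level_bounds}, $\hat h_{-6}\le3\varepsilon$ and $\hat h_6\le3\varepsilon u^{12}$. Lemma~\ref{robust} now shows that $s_{1-\omega_1}<\sigma/T$ and $\|x\|_\infty\le\varepsilon^{3/4}$.

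The remaining entries of $X-X^0$ outside $I_{\omega_1}$ are $\eta_1$, $\eta_2$, and the entries of $\Theta-\Theta_*$, $E-\Theta_*^T\Theta_*$ and $F$. We have $0\le\eta_1\le\sqrt{\eta_2}\le H\varepsilon^2$ and $\|W^T\Theta_*\|_F\le\varepsilon^{3/4}\sqrt{\Gamma v_0}\le\varepsilon^{3/4}$. So Lemma~\ref{lock} bounds all these entries by $2\varepsilon^{3/4}<\sigma/T$. Thus~\eqref{small_problem} is $(2^K,T)$-switching, and the theorem follows from Lemma~\ref{consequences}.
\end{proof}

\subsection{The sign of the optimal value}\label{sec:sign}
The value $v_0$ has exponential bitsize, so we cannot simply subtract it from the objective. We subtract the optimal value of a second problem instead.

\begin{proof}[Proof of Theorem~\ref{thm:sign}]
Let $N=2^K$, and let $v^*$ be the optimal value of~\eqref{small_problem}. Let $(\mathrm P')$ be~\eqref{small_problem} with the additional equation $2h_6=3h_{-6}$, and let $v'$ be its optimal value. Raising $h_6$ does not leave $\KK$. So we get a strictly feasible point of $(\mathrm P')$ as in the previous proof, by putting almost all weight on the state with $u=1$ and then raising $h_6$ to $3\varepsilon/2$. Hence $(\mathrm P')$ satisfies Assumption~\ref{slater}. Using that state alone gives
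\[
v'\le v_0+(3\varepsilon/2)^4<\lambda_N.
\]
By~\eqref{level_bounds}, an optimal point of $(\mathrm P')$ has $h_{-6}>2\varepsilon/3$, and so $h_6>\varepsilon$. With~\eqref{optimal_value}, we obtain $v'>v_0+\varepsilon^4\ge v^*$.

Eliminating $y$, we write the dual of $(\mathrm P')$ as a minimization problem in the slack matrix $S'$. A constant term in its objective is carried by a diagonal entry fixed to $1$. This problem satisfies Assumption~\ref{slater}, has rational data of polynomial bitsize, and attains its optimal value $-v'$ at some $S'_*$. Its direct sum with~\eqref{small_problem} has size $ke^{O(\sqrt{\log k})}$ and optimal value $v^*-v'<0$. We choose $k$ in terms of $n$ as before.

A trajectory as in the theorem passes in order through the positive objective values $\lambda_j-v'$. At such a point $(X,S')$, the first component has objective value at most $\lambda_j$. On the other hand, $(Y_j,S'_*)$ is feasible with objective value at most $\lambda_j-v'$. As in Lemma~\ref{consequences}(a), the form $s_0-s_1$ therefore alternates in sign on these $N$ points. This proves the lower bound.

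For the converse, consider any problem with integer data of bitsize $\tau$. Its optimal value is the only $v$ for which there are $G_1,G_2,y$ such that $X=G_1G_1^T$ and $(y,G_2G_2^T)$ are feasible and $\langle C,X\rangle=b^Ty=v$. The sum of the squares of these equations is a quartic in $O(n^2)$ variables. By Proposition~\ref{rag}(b), $v^*$ is a root of a nonzero integer polynomial with coefficients of bitsize $\tau2^{O(n^2)}$. If $v^*\neq0$, it follows that $|v^*|\ge2^{-\tau2^{O(n^2)}}$. The short-step IPM halves the duality gap every $O(\sqrt n)$ steps~\cite{Kl02,NN94}. It therefore brings the gap from $n$ to below $|v^*|$ in $\tau2^{O(n^2)}$ steps.
\end{proof}

\section{Concluding remarks and future research}\label{conclusion}
A single reparametrization makes the end of the central path analytic. Before that end is reached, the ratio of two diagonal entries may swing between tiny and huge values $2^{\Theta(n^2)}$ times, and $2^{n^{2-o(1)}}$ times even for small integer data. Every curve in a wide neighborhood of the central path must follow these swings. In the worst case, then, super-linear local convergence does not improve the exponent $n^{2+o(1)}$ which the short-step IPM and the algebraic algorithms already achieve.

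Our theorems concern methods whose steps stay feasible and $R$-central. They do not settle the complexity of exact SDO, but they show that a faster algorithm must leave this model. Two more specific questions remain.

\medskip\noindent
\textit{The exponent for small data.} The factor $e^{-O(\sqrt{\log n})}$ in Theorems~\ref{thm:small} and~\ref{thm:sign} comes only from Lemma~\ref{behrend}. We do not know whether it can be removed.

\medskip\noindent
\textit{Few constraints.} Our problems have both dimension and codimension $n^{2-o(1)}$. It would be interesting to determine the worst-case number of steps and the worst-case total curvature as joint functions of $m$ and $n$.

\end{document}
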